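\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gc}{\check G}
\newcommand{\Hc}{\check H}
\newcommand{\LG}{{}^L\!G}
\newcommand{\gc}{\check{\mathfrak g}}
\newcommand{\hc}{\check{\mathfrak h}}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
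\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\sW}{\mathsf W}
\newcommand{\sI}{\mathsf I}
\newcommand{\bg}{\mathbf g}
\newcommand{\one}{\mathbf 1}
\newcommand{\s}{\sigma}
\newcommand{\bs}{\boldsymbol\sigma}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Hk}{Hk}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}

\title{Diagonal cycles on Shtukas and endoscopic adjoint $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
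We compute the self-intersection number of the diagonal cycle on the moduli of $H\times H$-Shtukas, with a determinant line bundle inserted at each leg, at an elliptic Langlands parameter. The answer is a sum of higher derivatives of adjoint $L$-functions of endoscopic groups. This extends a theorem of Z.~Wang from geometrically strongly irreducible parameters to all elliptic ones, and also to every characteristic, to non-split groups, and to newforms of parahoric level. The proof finds the operator by which each determinant line bundle acts on the cohomology. It does not use the geometric Langlands correspondence.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation}

Since the work of Yun--Zhang \cite{YZ}, one expects intersection numbers on moduli of Shtukas with $r$ legs to compute $r$-th derivatives of $L$-functions. For the diagonal in a self-product, the relevant $L$-function is the adjoint one. Over number fields this is a conjecture of Chen--Lu--Zhang \cite{CLZ} on unitary and orthogonal Shimura varieties. Over function fields, related formulas for the trivial representation are due to Feng--Yun--Zhang \cite{FYZ} and Wang--Wei \cite{WW}.

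Wang \cite[Theorem 1.4]{Wang} proved a formula for the diagonal cycle, for all $r$ and all modification types, under four hypotheses. The group $H$ is split and almost simple. There is no level structure. The characteristic is one in which \cite{GR} applies. Finally, the parameter is \emph{geometrically strongly irreducible}: on the geometric fundamental group it is irreducible and centralized only by the center of $\Hc$. One input to his proof has since been strengthened by Liu \cite{Liu}, but we know of no extension of the theorem itself.

These hypotheses leave out unitary groups, ramified forms, and endoscopic parameters. We prove a formula that covers all three, in every characteristic. For stable parameters it has the same shape as Wang's, with the ramified Euler factors and the conductor included. In general there is one term for each element of the centralizer of the parameter, and this term involves only the adjoint $L$-function of the corresponding endoscopic group.

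\subsection{Main result}

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\FF_q$, and put $k=\overline{\mathbb Q}_\ell$ with $\ell\nmid q$. Let $G$ be a smooth affine group scheme over $C$ which has connected reductive generic fiber and is parahoric at every closed point. We assume only that the center of the generic fiber contains no nontrivial split torus. Let $j:U\hookrightarrow C$ be the locus where $G$ is reductive, and $\Sigma=(C\setminus U)(\overline\FF_q)$. Write $\sW$ for the Weil group of $U$, $\sI_v$ for the inertia group at $v\in\Sigma$, and $\LG=\Gc\rtimes\Gamma$ with $\Gamma$ finite.

A \emph{parameter} is a continuous homomorphism $\s:\sW\to\LG(k)$ over $\Gamma$. For $V\in\Rep(\LG)$, let $V_\s$ be the sheaf on $C$ obtained by applying the underived $j_*$ to the associated local system. In \S\ref{sec:central} we attach to each $v\in\Sigma$ an irreducible variety $\cX_v$ of homomorphisms $\sI_v\to\LG$, which depends only on $G$ near $v$. Every parameter occurring in the cohomology of $G$-Shtukas restricts to a point of $\cX_v$.

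\begin{defn}
Let $S_\s$ be the centralizer of $\s$ in $\Gc$.
\begin{itemize}
\item $\s$ is \emph{elliptic} if the Zariski closure of its image is reductive and $S_\s$ is finite. It is \emph{stable} if moreover $S_\s=Z(\Gc)^\Gamma$.
\item $\s$ is \emph{new} if, for each $v\in\Sigma$, the conjugacy class of $\s|_{\sI_v}$ has dimension at least $\dim\cX_v$.
\end{itemize}
\end{defn}

Thus a new parameter is as ramified as the level permits. The condition is empty when $\Sigma=\varnothing$, and it holds at every place of Steinberg type. See Remark \ref{rem:new} for other cases.

\subsubsection{Determinant classes}

Let $I=\{1,\dots,r\}$. The stack $\Sht_{G,I}\to C^I$ classifies chains of $G$-torsors
\[
\cE_0\dashrightarrow\cE_1\dashrightarrow\cdots\dashrightarrow\cE_r\cong\Fr^*\cE_0,
\]
the $i$-th modification taking place at $x_i$. A sequence $V_I=(V_i)$ in $\Rep(\LG)$ defines an intersection complex $\IC_{V_I}$, and we set $IH_c^*(V_I)=H_c^*(\Sht_{G,I},\IC_{V_I})$.

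Fix a representation of $G$ on a vector bundle $\cV$ over $C$. Put
\[
\cL_{\det,i}=\det R\Gamma(C,\cE_i\times^G\cV)\otimes\det R\Gamma(C,\cE_{i-1}\times^G\cV)^{-1},
\]
and let $c_i$ be its first Chern class. On coweights consider the form $\kappa(\lambda,\mu)=\sum_\chi\langle\chi,\lambda\rangle\langle\chi,\mu\rangle$, where $\chi$ runs over the weights of $\cV$ with multiplicity. Let $\Omega=\sum_aX_a\otimes X^a\in\gc\otimes\gc$ be the invariant symmetric tensor with Cartan component $\kappa$. One may rescale $c_i$ and $\Omega$ by a common rational number.

Let $\s$ be elliptic. Let $D$ be the image of $\Omega$ under
\[
\Hom(\gc^*_\s,\gc_\s)=H^2_{\mathrm{diag}}(C^2,\gc_\s\boxtimes\gc_\s)\to H^2(C^2,\gc_\s\boxtimes\gc_\s)\subset H^*(C,\gc_\s)^{\otimes2}.
\]
For a class $R$ in the target, write $R_{ij}$ for its pull-back along $(x_i,x_j):C^I\to C^2$, with the first copy of $\gc$ acting on $V_i$ and the second on $V_j$. If $i=j$, the two actions are composed. The operator $\Fr-1$ is invertible on $H^*(C,\gc_\s)$ by Lemma \ref{lem:elliptic}, so we may define
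\begin{equation}\label{eq:gaudin}
\bg_i=\sum_{j\in I}\bigl((1\otimes\varphi_{ij}(\Fr))D\bigr)_{ij},
\qquad
\varphi_{ij}(x)=\frac1{x-1}+\begin{cases}1&j<i,\\ 1/2&j=i,\\ 0&j>i.\end{cases}
\end{equation}
These classes have the form of Gaudin Hamiltonians.

\begin{thm}\label{thm:gaudin}
Let $\s$ be elliptic and new. There is a graded representation $\fA_\s$ of $S_\s$, independent of $V_I$, such that the $\s$-isotypic part of $IH_c^*(V_I)$ is a direct summand of the form
\[
IH_c^*(V_I)_\s=\Bigl(\fA_\s\otimes\bigotimes_{i\in I}H^*(C,V_{i,\s})\Bigr)^{S_\s}.
\]
The class $c_i$ preserves this summand and acts on it by cup product with $\bg_i$.
\end{thm}

\subsubsection{Diagonal cycle and endoscopic adjoint $L$-functions}

Let $H$ be a group scheme as above with a representation $\cV$, and take $G=H\times H$, acting on $\cV$ through the first factor. Let $\lambda_I=(\lambda_i)$ be a sequence of $\Gamma$-orbits of dominant coweights of $H$. Let $V_{\lambda_i}\in\Rep({}^L\!H)$ correspond to the intersection complex of the associated union of Schubert varieties. We write $IH_c^*(\Sht_{G,\le\lambda_I})$ for the cohomology attached to $(V_{\lambda_i}\boxtimes V_{\lambda_i})_{i\in I}$.

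Let $\s$ be a new elliptic parameter of $H$, and $\s^\vee$ its image under the Chevalley involution. Put $\bs=(\s,\s^\vee)$ and $\bs^\vee=(\s^\vee,\s)$. The diagonal $\Sht_{H,\le\lambda_I}\to\Sht_{G,\le\lambda_I}$ gives linear forms $[\Delta]_{\bs}$ and $[\Delta]_{\bs^\vee}$ on the two isotypic parts (\S\ref{sec:pairing}). We define
\begin{equation}\label{eq:defI}
\cI_{\lambda_I}(\s)=[\Delta]_{\bs}(c_1\cdots c_r\,z),
\quad\text{where } z\in IH_c^*(\Sht_{G,\le\lambda_I})_{\bs}\text{ satisfies }\langle z,-\rangle=[\Delta]_{\bs^\vee}.
\end{equation}
When the intersection pairing $\langle-,-\rangle$ is perfect, this is the dual pairing of the two cycle classes studied in \cite{Wang}.

The $\s$-part of the cohomology of the generic fiber of $\Sht_{H,\le\lambda_I}$, modulo the radical of its intersection pairing, is $(A_\s\otimes\bigotimes_iV_{\lambda_i})^{S_\s}$ for a representation $A_\s$ of $S_\s$ independent of $\lambda_I$ (Lemma \ref{lem:radical}). Its invariants are the cusp forms on $\Bun_H(\FF_q)$ with parameter $\s$. We denote their dimension by $m(\s)$.

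For endomorphisms $E_1,\dots,E_r$ of the Weil sheaf $\hc_\s$, set
\begin{equation}\label{eq:Lambda}
\Lambda(s_1,\dots,s_r)=q^{-\frac12\sum_is_i\str(E_i)}\prod_{n=0}^2\det\bigl(1-\Fr\,q^{-s_rE_r}\cdots q^{-s_1E_1},\,H^n(C,\hc_\s)\bigr)^{(-1)^{n+1}},
\end{equation}
where $\str$ is the alternating trace on $H^*(C,\hc_\s)$, and put
\[
\mathscr L_\s(E_1,\dots,E_r)=\frac1{(\log q)^r\,\Lambda(0)}\,\frac{\partial^r\Lambda}{\partial s_1\cdots\partial s_r}(0).
\]
If $\hc_\s=\bigoplus_a\cF_a$ and $E_i$ acts on $\cF_a$ by a scalar $\epsilon_{i,a}$, then \eqref{eq:Lambda} equals $\prod_a\Lambda(\sum_i\epsilon_{i,a}s_i,\cF_a)$. Here
\[
\Lambda(s,\cF)=q^{((g-1)\operatorname{rk}\cF+\frac12\operatorname{cond}\cF)s}L(s,\cF),
\]
and $\operatorname{cond}$ is the degree of the Artin conductor. Finally, for $h\in S_\s$ define
\[
E_\lambda(h)\in\End(\hc_\s),\qquad E_\lambda(h)X=\sum_a\tr(hXX_a,V_\lambda)\,X^a .
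\]

\begin{thm}\label{thm:main}
Let $\s$ be a new elliptic parameter of $H$ with $\dim A_\s<\infty$. Then a class $z$ as in \eqref{eq:defI} exists, $\cI_{\lambda_I}(\s)$ does not depend on it, and
\[
\cI_{\lambda_I}(\s)=\frac1{|S_\s|}\sum_{h\in S_\s}\tr(h,A_\s)\;\mathscr L_\s\bigl(E_{\lambda_1}(h),\dots,E_{\lambda_r}(h)\bigr).
\]
In the term indexed by $h$, one may replace $\hc$ by the endoscopic Lie algebra $\hc^h$.
\end{thm}

The finiteness of $A_\s$ is needed for the statement to make sense. It holds whenever the generic fiber of $H$ is split, and whenever $\s$ is stable (Lemma \ref{lem:radical}). It is expected in general \cite[\S1]{LZ}.

\begin{cor}\label{cor:stable}
Suppose that the generic fiber of $H$ is absolutely almost simple, that $\s$ is stable and new, and that $\Sht_{H,\le\lambda_I}\ne\varnothing$. Put $\epsilon_\lambda=\tr(\sum_aX_aX^a,V_\lambda)/\dim\hc$. Then
\[
\cI_{\lambda_I}(\s)=\frac{m(\s)\prod_i\epsilon_{\lambda_i}}{L(0,\hc_\s)}\Bigl(\frac1{\log q}\frac d{ds}\Bigr)^r\Lambda(s,\hc_\s)\Big|_{s=0}.
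\]
\end{cor}

\begin{remark}
In \cite{Wang} the chain of torsors is read in the opposite direction. After this translation, his determinant line bundle is ours for $\cV=\Lie H$, divided by twice the dual Coxeter number. Under his hypotheses $m(\s)=1$ by \cite[Proposition 4.1]{Wang}, so Corollary \ref{cor:stable} contains his main theorem.
\end{remark}

\begin{remark}
Among semisimple parameters of weight zero, the elliptic ones are exactly those for which $L(s,\hc_\s)$ has no pole at $s=0$. So the theorem covers the whole tempered range in which the right-hand side is defined. We do not treat non-tempered parameters, oldforms, or level deeper than parahoric.
\end{remark}

\subsubsection{Examples}
Let $H$ be generically split $\mathrm{SO}_{2n+1}$, let each $V_{\lambda_i}$ be the standard representation of $\mathrm{Sp}_{2n}$, and use the normalization of \cite{Wang}. An element $h\in S_\s$ decomposes $\s$ into eigenspaces $\s_+\oplus\s_-$, and its term $\mathscr L_\s$ is
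\[
\Bigl(\frac2{\log q}\frac d{ds}\Bigr)^r\,\frac{\Lambda(s,\Sym^2\s_+)\,\Lambda(-s,\Sym^2\s_-)}{\Lambda(0,\Sym^2\s_+)\,\Lambda(0,\Sym^2\s_-)}\bigg|_{s=0}.
\]

Next let $H$ be a unitary group, $\cV$ its tautological representation viewed over $C$, and each $\lambda_i$ the orbit of $(1,0,\dots,0)$. Then $E_{\lambda_i}(1)=4$. For stable $\s$ and even $r$, the formula of Corollary \ref{cor:stable} holds with $\epsilon_{\lambda_i}=4$, and $L(s,\hc_\s)$ is an Asai $L$-function. This is a function field counterpart of the unitary case of \cite{CLZ}.

\subsection{Strategy}

We characterize the classes $c_i$ by three relations. Exchanging two adjacent legs changes $c_i$ by the Casimir tensor on the diagonal. A partial Frobenius multiplies $c_i$ by $1$ or by $q$. Under fusion of two legs the classes add. The $\bg_i$ satisfy the same relations. By weights, the difference is then a tensor derivation commuting with $\s$, and ellipticity forces it to vanish. This is the content of \S\ref{sec:action}. In \S\ref{sec:diag}, the trace of $\bg_1\cdots\bg_r$ is expanded as a sum over permutations and matched with a derivative of \eqref{eq:Lambda}.

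The local statements are proved in \S\ref{sec:local}. In \S\ref{sec:coh} we split off the elliptic part of the cohomology, and show that for new parameters it has no summand supported on the bad fibers.

Several ideas are borrowed. The description of the elliptic part of the generic fiber, by a construction of Drinfeld, is due to Lafforgue--Zhu \cite{LZ}. We rely on the smoothness and nearby cycles theorems of Xue, Salmon and Eteve--Xue \cite{Xue2,Sal,EX}. Solving for tautological classes by inverting $\Fr-1$ is in the spirit of \cite{FYZ}. The exchange relation is a relative of the commutator relations in \cite{LW,WW,Liu}, and its proof adapts Ginzburg's observation that the determinant class is a tensor derivation (see \cite{YZhu}). Our use of the monodromy of central sheaves follows \cite{AB,Bez}.

\subsection{Notations}

Cohomology and $\Hom$ are taken over $\overline\FF_q$. We fix $k\cong\mathbb C$ and trivialize $k(1)$, so the geometric Frobenius $\Fr$ multiplies first Chern classes by $q$.

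Let $\Hk\to C$ be the local Hecke stack. Over $U$ it carries the Satake sheaves $\Sat(V)$, which are fiberwise perverse and pure of weight zero \cite[\S12]{VLaf}. Let $\IC_V$ be the intermediate extension of $\Sat(V)$ to $\Hk$, and $\IC_{V_I}$ the pull-back of $\boxtimes_i\IC_{V_i}$ along the local model map $\Sht_{G,I}\to\Hk^I$. Let $K(V_I)$ be the direct image of $\IC_{V_I}$ with compact support on $C^I$. It is an inductive system indexed by open substacks of finite type, and we identify it with the functor it represents on $D^b_c(C^I)$. Thus $IH_c^*(V_I)=H^*(C^I,K(V_I))$.

We use two facts on weights \cite{Del,BBD}. If $\cQ$ has weights $\le0$ and $\cQ'$ has weights $\ge0$ as complexes, then $\Ext^n(\cQ,\cQ')$ has weights $\ge n$. If $\cF$ is a local system on $U$, pure of weight zero, then $j_*\cF$ is a pure complex and $H^n(C,j_*\cF)$ is pure of weight $n$.

\section{Determinant classes on Hecke stacks}\label{sec:local}
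This section contains the local input. Only \S\ref{sec:exchange} and \S\ref{sec:systems} are needed when $\Sigma=\varnothing$.

\subsection{The exchange relation}\label{sec:exchange}

Let $Y=C^2\setminus\{(v,v):v\in\Sigma\}$, and let $\delta:U\to Y$ be the diagonal. Two modifications at $x_1,x_2$ can be made in the order $12$ or $21$. Forgetting the middle torsor maps both iterated local Hecke stacks to the Beilinson--Drinfeld Hecke stack over $C^2$. Over $Y$, the two direct images of the twisted product of $\IC_{V_1}$ and $\IC_{V_2}$ are canonically the same complex $\cS$. It is universally locally acyclic over $U^2$, and $\delta^*\cS=\Sat(V_1\otimes V_2)$.

The $\cL_{\det,i}$ are relative determinants of lattices, so they live on the local stacks. They give morphisms $c_i^{12},c_i^{21}:\cS\to\cS[2]$. For $\Theta\in\End(\delta^*\cS)$, let $\Theta[\delta]$ be the composite
\[
\cS\to\delta_*\delta^*\cS\xrightarrow{\ \Theta\ }\delta_*\delta^*\cS\to\cS[2],
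\]
whose last arrow is induced by the Gysin map $\delta_*k\to k[2]$ on $Y$.

\begin{prop}\label{prop:exchange}
We have $c_1^{21}-c_1^{12}=c_2^{12}-c_2^{21}=\Omega[\delta]$.
\end{prop}

\begin{proof}
The first equality holds because $\cL_{\det,1}\otimes\cL_{\det,2}$ does not involve the middle torsor. Off the diagonal the two iterated stacks coincide, and so do the two bundles $\cL_{\det,2}$. This identification gives a null-homotopy of $c_2^{12}-c_2^{21}$ off the diagonal. Hence the difference has a canonical lift
\[
\Theta_{V_1,V_2}\in\Hom(\cS,\delta_*\delta^!\cS[2])=\End(\delta^*\cS),
\]
where the equality comes from local acyclicity. We must show $\Theta=\Omega$. The construction is \'etale local on $U$, so we may assume that $G$ is split. Then $\Theta_{V_1,V_2}$ is an endomorphism of $V_1\otimes V_2$, natural in $V_1,V_2\in\Rep(\Gc)$.

With three legs, the identifications of the bundles $\cL_{\det,3}$ are transitive. Therefore
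\[
c_3^{123}-c_3^{312}=(c_3^{123}-c_3^{132})+(c_3^{132}-c_3^{312})
\]
as classes with support in $\{x_1=x_3\}\cup\{x_2=x_3\}$. Restriction to $x_1=x_2$ gives $\Theta_{V_1\otimes V_2,V_3}=\Theta_{V_2,V_3}+\Theta_{V_1,V_3}$. The first equality of the proposition also holds with supports, so $\Theta$ is symmetric. It is thus a tensor derivation in each variable, that is, an invariant element of $\gc\otimes\gc$. Such an element is determined by its Cartan component, and hence by its eigenvalues on $V_{\lambda+\mu}\subset V_\lambda\otimes V_\mu$ for dominant $\lambda,\mu$.

Let $\cE$ be the trivial torsor under a maximal torus, and pull back along the section $\cE\dashrightarrow\cE(\lambda x_1+\mu x_2)$. Over this section the middle torsor is unique in either order. So $\cS$ becomes a shifted constant sheaf of rank one, which on the diagonal is a stalk of $\Sat(V_{\lambda+\mu})$. For integers $a,b$, the relative determinant of $\mathcal O(ax_1+bx_2)$ and $\mathcal O(ax_1)$ is that of $\mathcal O(bx_2)$ and $\mathcal O$, twisted by $ab$ times the diagonal. Summing over the weights of $\cV$, we find that the eigenvalue is $\kappa(\lambda,\mu)$.
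\end{proof}

\subsection{Fusion at the bad places}
Let $*$ denote fiberwise convolution on $\Hk$. The next lemma is an instance of the lifting principle of \cite{BBFGK}.

\begin{lemma}\label{lem:fusion}
The Satake isomorphism over $U$ extends to a morphism $\IC_V*\IC_{V'}\to\IC_{V\otimes V'}$ over $C$.
\end{lemma}

\begin{proof}
Let $i$ be the inclusion of the fibers over $\Sigma$. The obstruction is a Frobenius-invariant element of $\Ext^1(i^*(\IC_V*\IC_{V'}),i^!\IC_{V\otimes V'})$. This group has weights $\ge1$.
\end{proof}

\subsection{Drinfeld's construction}\label{sec:systems}
Let $\Pi$ be a group with a map to $\Gamma$. A \emph{$\Pi$-system} is a $k$-linear functor $N$ on $\Rep(\Gc)$, together with actions of $\Pi^n$ on $N(V\otimes W_1\otimes\cdots\otimes W_n)$ for $V\in\Rep(\Gc)$ and $W_a\in\Rep(\LG)$. The actions are required to be natural, and compatible with permuting factors, merging factors, and inserting the trivial representation.

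Let $R_\Pi$ be the coordinate ring of the affine scheme of all homomorphisms $\Pi\to\LG$ over $\Gamma$. By the formal construction of \cite[\S6]{LZ}, the assignment $N\mapsto M=N(\mathcal O(\Gc))$ identifies $\Pi$-systems with $\Gc$-equivariant $R_\Pi$-modules. The inverse is $N(V)=(M\otimes V)^{\Gc}$, with $\Pi$ acting through the universal homomorphism. In particular an equivariant matrix $B:V\otimes R_\Pi\to V'\otimes R_\Pi$ induces a map $N(B):N(V)\to N(V')$. These maps respect composition and commute with morphisms of systems.

\subsection{Central sheaves and new parameters}\label{sec:central}
Let $v\in\Sigma$. Nearby cycles of Satake sheaves define a functor $Z_v$ from $\Rep(\Gc)$ to perverse sheaves on the fiber $\Hk_v$. It is monoidal and central, and convolution with $Z_v(V)$ is exact (\cite{Gai}, \cite[Appendix]{Bez}; see \cite{HR}, \cite[\S4]{Sal} for parahoric models). The inertia actions on the factors of $Z_v(V)*Z_v(W_1)*\cdots*Z_v(W_n)$ make it an $\sI_v$-system. For $V\in\Rep(\LG)$, the restriction of $\IC_V$ to $\Hk_v$ is the perverse sheaf of invariants
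\[
Z_v^0(V)=Z_v(V)^{\sI_v}.
\]
Let $\mathfrak a_v\subset R_{\sI_v}$ be the annihilator of $Z_v(\mathcal O(\Gc))$, and define $\cX_v=\Spec(R_{\sI_v}/\mathfrak a_v)$.

\begin{lemma}\label{lem:Xv}
The scheme $\cX_v$ is integral and of finite type. An open subgroup of wild inertia lies in the kernel of all its points.
\end{lemma}

\begin{proof}
Let $W$ be a faithful representation of $\LG$. A linear relation among elements of $\sI_v$ acting on $Z_v(W)$ also holds on every $Z_v(V)*Z_v(W)$. It therefore holds for the universal homomorphism modulo $\mathfrak a_v$. Now $\End Z_v(W)$ is finite-dimensional, and wild inertia has finite image in it. This gives finite type and the last assertion.

A finite-dimensional subrepresentation $A\subset R_{\sI_v}$ gives a map $d_A:Z_v(A)\to Z_v(\one)$, and the induced map $Z_v(V\otimes A)\to Z_v(V)$ is $1*d_A$. So $A\subset\mathfrak a_v$ if and only if $d_A=0$. The unit $Z_v(\one)$ is simple, so otherwise $d_A$ is surjective. If $d_A$ and $d_{A'}$ are surjective, then so is $d_A\circ(1*d_{A'})$, by exactness of convolution. Hence $AA'\not\subset\mathfrak a_v$. Thus $\mathfrak a_v$ is prime among $\Gc$-stable ideals. Its minimal primes are stable because $\Gc$ is connected, and a product of their powers lies in $\mathfrak a_v$. So $\mathfrak a_v$ is prime.
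\end{proof}

\begin{remark}\label{rem:new}
The following descriptions are not used in the proofs.
\begin{enumerate}
\item If $G$ splits over an unramified extension at $v$, inertia acts on $Z_v$ tamely and unipotently \cite{Gai}. So $\cX_v$ is the closure of one unipotent class, and regular unipotent monodromy is always new. By \cite{Bez}, the class is the one Lusztig attaches to the two-sided cell of the longest element of the Weyl group of the parahoric; compare \cite[Theorem 1.1]{Sal}. For $\mathrm{PGL}_n$, monodromy of Jordan type $\mu$ is new for the parahoric whose blocks form the transpose partition.
\item If the parahoric is special over the maximal unramified extension, the ramified Satake equivalence \cite{Zhu,Ric} shows that $\cX_v$ is a single conjugacy class. Every parameter that occurs is then new at $v$.
\end{enumerate}
\end{remark}

\section{The elliptic part of the cohomology of Shtukas}\label{sec:coh}
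We fix a new elliptic parameter $\s$ of $G$ and construct the summand appearing in Theorem \ref{thm:gaudin}.

\subsection{Operations on the legs}\label{sec:operations}
For an ordering $o$ of $I$, write $K^o$ and $c_i^o:K^o\to K^o[2]$ for the complex $K(V_I)$ and its determinant classes when the modifications are made in that order. The operations of \cite{VLaf} affect these classes as follows.
\begin{enumerate}
\item[(a)] \emph{Exchange.} Let $o'$ be obtained from $o$ by moving $i$ from just before $j$ to just after $j$. Then $K^o\cong K^{o'}$ on the complement $Y_{ij}$ of $\{x_i=x_j\in\Sigma\}$. By Proposition \ref{prop:exchange} and base change,
\[
c_i^{o'}-c_i^o=c_j^o-c_j^{o'}=\Omega_{ij}[\delta_{ij}].
\]
The other classes are unchanged, as they do not involve the middle torsor.
\item[(b)] \emph{Partial Frobenius.} Let $o$ begin with $j$, and let $o'$ be obtained by moving $j$ to the end. Sending a Shtuka to $\cE_1\dashrightarrow\cdots\dashrightarrow\Fr^*\cE_0\dashrightarrow\Fr^*\cE_1$ is a universal homeomorphism, and gives $\Fr_j^*K^{o'}\cong K^o$. Under it,
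\[
\Fr_j^*c_j^{o'}=q\,c_j^o,\qquad \Fr_j^*c_i^{o'}=c_i^o\quad(i\ne j).
\]
\item[(c)] \emph{Fusion.} Lemma \ref{lem:fusion} gives a map $K(V_1,V_2,V_3,\dots)|_{x_1=x_2}\to K(V_1\otimes V_2,V_3,\dots)$. It is an isomorphism where $x_1\in U$, and it intertwines $c_1+c_2$ with the class of the merged leg.
\end{enumerate}

By (a), the position of a leg confined to $U$ does not matter, so such a leg has its own partial Frobenius. For a closed point $u\in U$ and $W\in\Rep(\LG)$, we can therefore define an endomorphism $T_{W,u}$ of $K(V_I)$ on all of $C^I$, as in \cite[\S6]{VLaf}. One creates two legs $W,W^*$ at $u$, applies the partial Frobenius of the first $\deg u$ times, and annihilates them. These operators commute with each other, with Frobenius, with morphisms of representations, with (a) and (b), and with (c) over $U$.

\begin{lemma}\label{lem:order1}
Each commutator $[c_i,T_{W,u}]$ commutes with every $T_{W',u'}$.
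\end{lemma}

\begin{proof}
Put the two auxiliary legs first. Creation and annihilation commute with $c_i$. By (a) and (b), the commutator of $c_i$ with the partial Frobenius of an auxiliary leg $0$ is, up to sign, the composite of that partial Frobenius with $\Omega_{0i}[\delta_{0i}]$. So $[c_i,T_{W,u}]$ is a sum of composites of creation, annihilation, partial Frobenius and $\Omega_{0i}[\delta_{0i}]$. Each of these commutes with $T_{W',u'}$.
\end{proof}

\subsection{Smoothness and nearby cycles}
Let $X=(X_v)_{v\in\Sigma}$ with $X_v\in D^b_c(\Hk_v)$. Consider Shtukas with a fixed leg at each $v$, carrying $X_v$, and with further legs in $U$, carrying Satake sheaves. For a sheaf $\cQ$ on $\Hk_v$, let $X*\cQ$ be obtained by replacing $X_v$ with $X_v*\cQ$.

\begin{thm}[Xue, Salmon, Eteve--Xue]\label{thm:smooth}
Let $b\in\mathbb Z$.
\begin{enumerate}
\item The compactly supported cohomology sheaves of degree $b$ on the powers of $U$ are ind-lisse. With partial Frobenius and fusion, their stalks form a $\sW$-system $N_X^b$.
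\item Nearby cycles at $v$ commute with the direct image. This gives an isomorphism $N^b_{X*Z_v(V)}(W)\cong N^b_X(V\otimes W)$, natural in $X$, of $\sW$-systems in $W$ and of $\sI_v$-systems in $V$.
\end{enumerate}
\end{thm}

Without fixed legs this is \cite{Xue2}. With one fixed leg carrying an arbitrary complex it is in \cite[\S2]{EX}. Further fixed legs do not affect the proof. Indeed, the constancy of the sheaves on powers of the geometric generic point, and the action of the Weil groups, follow formally from fusion and partial Frobenius at the moving legs \cite[\S3]{Sal}. The canonical map in (2) commutes with restriction to diagonals, so it is compatible with tensor products in $V$. Its inverse is then the composite
\[
N_X^b(V\otimes W)\to N^b_{X*Z_v(V)*Z_v(V^*)}(V\otimes W)\to N^b_{X*Z_v(V)}(V^*\otimes V\otimes W)\to N^b_{X*Z_v(V)}(W).
\]
The same argument at the points of $U$ gives lissity.

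Let $M$ be the equivariant $R_\sW$-module of $N^b_X$. Then $T_{W,u}$ acts on $M$ by the function $\tau\mapsto\tr(\tau(\Fr_u),W)$. By (2), each ideal $\mathfrak a_v$ annihilates $M$.

\subsection{Isolating the elliptic parameters}
The next lemma is standard; compare \cite[\S4]{LZ}.

\begin{lemma}\label{lem:elliptic}
A parameter $\tau$ is elliptic if and only if $\gc_\tau|_U$ has no trivial subquotient. In that case every $V_\tau$ is pure of weight zero, $\Fr-1$ is invertible on $H^*(C,\gc_\tau)$, and $H^1(\sW,\gc_\tau)=0$.
\end{lemma}

\begin{proof}
If $\tau$ is elliptic, then $\gc_\tau|_U$ is semisimple with invariants $\Lie S_\tau=0$. Conversely, suppose there is no trivial subquotient. The semisimplification of $\tau$ then has finite centralizer. It lies in the closure of the conjugacy class of $\tau$, so the two are conjugate for dimension reasons.

For elliptic $\tau$, the Zariski closure of the image is reductive with finite center, so its characters have finite order. Purity follows from \cite{LLaf}. Now $\Fr-1$ is invertible on $H^0$ by ellipticity, and on the higher cohomology of $C$ and of $U$ by weights.
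\end{proof}

By Lemma \ref{lem:Xv} there is a ramification bound satisfied by $\gc_\s$, and by $\gc_\tau$ whenever $\tau|_{\sI_v}\in\cX_v$ for all $v$. Let $\mathcal R$ be the set of semisimple Weil local systems on $U$ of rank $\dim\gc$ that satisfy this bound. We use two theorems of Deligne \cite{EK}. First, only finitely many irreducible constituents occur in $\mathcal R$, up to twists by characters $\alpha^{\deg}$. Second, the members of $\mathcal R$ are determined by their characteristic polynomials at a fixed finite set of closed points $u$.

Let $\TT$ be the polynomial algebra on the $T_{\wedge^a\gc,u}$, for these $u$ and $1\le a\le\dim\gc$. Let $\fm\subset\TT$ be the maximal ideal defined by $\s$. Let $\Xi$ be the set of conjugacy classes of elliptic $\tau$ with $\gc_\tau\cong\gc_\s$ and $\tau|_{\sI_v}\in\cX_v$ for all $v$. The conjugacy class of $\tau|_{\sI_v}$ has dimension $\dim\gc-\dim\gc^{\tau(\sI_v)}$. Since $\s$ is new, this class is dense in $\cX_v$ for every $\tau\in\Xi$.

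\begin{lemma}\label{lem:isolate}
The system $N=N_X^b$ is a direct sum $N_\fm\oplus N'$. Every element of $N'(V)$ is killed by an element of $\TT\setminus\fm$, and
\[
N_\fm(V)=\bigoplus_{\tau\in\Xi}(\fA_\tau(N)\otimes V)^{S_\tau}
\]
for representations $\fA_\tau(N)$ of $S_\tau$, with $\sW$ acting through $\tau$. Morphisms between systems of this last form are the same as families of $S_\tau$-equivariant maps between the multiplicity spaces.
\end{lemma}

\begin{proof}
Let $M_0\subset M$ be a finite-dimensional $\Gc$-stable subspace, and $R'$ the quotient of $R_\sW$ by its annihilator. Take a faithful $W$. By ind-lissity, $M_0\otimes W$ generates a finite-dimensional continuous representation of the geometric fundamental group. So the matrix entries of that group vary continuously in a finite-dimensional subspace of $R'$. Hence $R'$ is finitely generated, its $k$-points are parameters, and its tangent vectors are continuous cocycles. All its points restrict into the $\cX_v$.

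By Lemma \ref{lem:elliptic}, the tangent space of $\Spec R'$ at an elliptic point is that of the orbit. So the reduced orbit is open in $\Spec R'$. It is also closed, because a point of its closure has the same adjoint traces and is therefore elliptic too. Thus $\Spec R'$ is the disjoint union of finitely many orbits $\Gc/S_\tau$ and a scheme with no elliptic points.

For a non-elliptic point, the semisimplified adjoint local system has the form $k\oplus\bigoplus_{a=1}^n\alpha_a^{\deg}\otimes\cF_a$, with $(\cF_a)$ taken from a finite list. For fixed $(\cF_a)$, the map $\mathbb A^n\to\Spec\TT$ sending $(\alpha_a)$ to the characteristic polynomials is finite, so its image is closed. The image misses $\fm$: use Deligne's second theorem if all $\alpha_a\ne0$, and the vanishing of the determinant otherwise. Hence an element of $\TT\setminus\fm$ vanishes on all the components of $\Spec R'$ other than the orbits in $\Xi$, and a power of it is zero on these components.

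Now let $M_0$ vary, and use that equivariant sheaves on $\Gc/S_\tau$ are representations of $S_\tau$.
\end{proof}

When every $X_v$ is the unit, write $\fA^b_\tau=\fA_\tau(N^b_X)$ and $\fA_\tau=\bigoplus_b\fA^b_\tau[-b]$. If $\s\notin\Xi$, then $\s$ does not occur and we put $\fA_\s=0$. Define a sheaf on $C^I$ by
\[
\cP^b(V_I)=\bigoplus_{\tau\in\Xi}\cP^b_\tau(V_I),\qquad \cP^b_\tau(V_I)=\bigl(\fA_\tau^b\otimes\boxtimes_{i\in I}V_{i,\tau}\bigr)^{S_\tau}.
\]

\subsection{Absence of vertical classes}
Stratify $C^I$ according to which legs lie at which points of $\Sigma$. On each stratum, $\cH^b(K(V_I))$ is one of the ind-lisse sheaves of Theorem \ref{thm:smooth}, with $X_v$ the convolution of the $Z_v^0(V_i)$ for $x_i=v$. By Lemma \ref{lem:isolate}, each constructible subsheaf of $\cH^b(K(V_I))$ is killed by $t\fm$ for some $t\notin\fm$. So the kernel $\cH^b(K(V_I))_\fm$ of $\fm$ is a direct summand. The next proposition is the only place where newness is used.

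\begin{prop}\label{prop:novertical}
We have $\cH^b(K(V_I))_\fm\cong\cP^b(V_I)$.
\end{prop}

\begin{proof}
Fix $X$, $v$ and $\tau\in\Xi$, and write $Z=Z_v$. For $\cQ$ perverse on $\Hk_v$, put $\Phi(\cQ)=\fA_\tau(N^b_{X*\cQ})$. Theorem \ref{thm:smooth}(2) gives
\[
\Phi(\cQ*Z(A))\cong\Phi(\cQ)\otimes A,
\]
naturally in $\cQ$, and an equivariant matrix over $R_{\sI_v}$ acts on the right through its value at $\tau$. We first show that, for $V\in\Rep(\LG)$,
\begin{equation}\label{eq:invariants}
\Phi(Z^0(V))\xrightarrow{\ \sim\ }\Phi(Z(V))^{\sI_v}.
\end{equation}

Choose $\gamma_1,\dots,\gamma_n\in\sI_v$ such that the $\gamma_a-1$ span the image of the augmentation ideal in $\End Z(V)$. They form an equivariant matrix $B$ from $V$ to $V'=V^{\oplus n}$. We have $Z^0(V)=\ker Z(B)$, and the target of \eqref{eq:invariants} is $\ker\Phi(Z(B))$. Let $m$ be the rank of $B$ at $\tau$. The orbit of $\tau|_{\sI_v}$ is dense in the integral scheme $\cX_v$, so the minors of $B$ of size $m+1$ lie in $\mathfrak a_v$.

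Put $A=\wedge^mV\otimes\wedge^mV'^*$. The minors of size $m$ form an equivariant matrix $d$ from $A$ to $\one$. The adjugates of the corresponding submatrices, which are the derivatives of these minors, form an equivariant matrix $B'$ from $V'\otimes A$ to $V$. For matrices of rank at most $m$ one has $B\circ B'\circ(B\otimes1)=B\otimes d$, as one checks on a single minor in block form. Hence
\[
\pi=Z\bigl(1\otimes d-B'\circ(B\otimes1)\bigr):Z(V)*Z(A)\to Z(V)
\]
takes values in $Z^0(V)$. Its restriction to $Z^0(V)*Z(A)$ is $1*Z(d)$.

Choose $a\in A$ such that $d(a)$ has value $1$ at $\tau$, and define $p:\Phi(Z(V))\to\Phi(Z^0(V))$ by $p(y)=\Phi(\pi)(y\otimes a)$. Then $p$ is a left inverse to $\Phi(Z^0(V))\to\Phi(Z(V))$. The composite in the other order is the identity on $\ker\Phi(Z(B))$. This proves \eqref{eq:invariants}.

Over $U^I$ the proposition is Lemma \ref{lem:isolate}. Since $\cP^b(V_I)$ is the underived direct image of its restriction to $U^I$, we get a map $\cH^b(K(V_I))_\fm\to\cP^b(V_I)$. We show that it is bijective at $x\in C^I(\overline\FF_q)$ by induction on the number of legs in $\Sigma$. Let $i$ be the last such leg, and restrict to the line on which only $x_i$ varies. The map is generically bijective on this line by induction. On both sides, the stalk at $x$ is the space of inertia invariants in the generic stalk; for the source this is \eqref{eq:invariants}. So the map is bijective at $x$.
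\end{proof}

\subsection{Splitting the complex}

\begin{prop}\label{prop:split}
The complex $K=K(V_I)$ has a canonical decomposition $K_\fm\oplus K'$, preserved by each $c_i$. There is a unique Frobenius-equivariant isomorphism
\begin{equation}\label{eq:split}
K_\fm\cong\bigoplus_b\cP^b(V_I)[-b]
\end{equation}
inducing that of Proposition \ref{prop:novertical} on cohomology sheaves.
\end{prop}

\begin{proof}
Consider the $\TT$-modules in which each element is killed by $t\fm^n$ for some $n$ and some $t\notin\fm$. As $\TT$ is noetherian, they are closed under subquotients and extensions. Each is the direct sum of its $\fm$-power torsion and of the elements killed by some $t\notin\fm$, and this decomposition is exact. For constructible $\cQ$, the modules $\Ext^a(\cQ,\cH^b(K))$ are of this kind, hence so is $\Hom(\cQ,K[n])$. This defines $K_\fm$ and $K'$, and gives a spectral sequence
\[
\Ext^a(\cQ,\cP^b(V_I))\Rightarrow\Hom(\cQ,K_\fm[a+b]).
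\]

If $\cQ$ is a sheaf of weight zero, the column $a$ has weights $\ge a$. So the weight zero part of $\Hom(\cQ,K_\fm[b])$ maps isomorphically onto that of $\Hom(\cQ,\cP^b(V_I))$. Write $\cP^b(V_I)$ as a direct sum of constructible pure sheaves and apply this to their inclusions. This gives a unique equivariant map from the right side of \eqref{eq:split} to the left. It is an isomorphism by the spectral sequence.

For $t\in\TT$, Lemma \ref{lem:order1} gives $t^{n+1}c_i=c_it^{n+1}-(n+1)[c_i,t]t^n$. So $c_i$ preserves $t$-power torsion for every $t$, and therefore preserves both summands.
\end{proof}

These decompositions are compatible with pull-back. We define $IH_c^*(V_I)_\s=\bigoplus_bH^{*-b}(C^I,\cP^b_\s(V_I))$, the cohomology of the summand on whose generic fiber the excursion operators act through $\s$. It has the form stated in Theorem \ref{thm:gaudin}.

\begin{remark}\label{rem:weights}
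Suppose that the sheaves $\cQ^b$ have weights $\le0$ and the sheaves $\cQ'^b$ are sums of pure complexes of weight zero. A morphism $\bigoplus\cQ^b[-b]\to\bigoplus\cQ'^b[-b]$ which commutes with a power of Frobenius has no component in a positive $\Ext$ group. It is therefore the direct sum of the maps it induces on cohomology sheaves. In particular, the isomorphisms (a) and (b) of \S\ref{sec:operations} respect \eqref{eq:split}.
\end{remark}

\section{Action of the determinant classes}\label{sec:action}
We now prove Theorem \ref{thm:gaudin}. The group $H^a(C^I,\cP^b(V_I))$ is pure of weight $a$, and $c_i$ raises both the degree and the weight by $2$. So on cohomology $c_i$ preserves $b$. The same holds after fixing some of the legs at points of $U$.

Fix $b$ and write $\cP=\cP^b(V_I)$. From now on $c_i^o\in\Ext^2(\cP,\cP)$ denotes the corresponding diagonal block. Let $\bg_i^o\in\Ext^2(\cP,\cP)$ be given on the summand $\tau$ by \eqref{eq:gaudin}, formed with $\tau$ and the ordering $o$. Put
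\[
a_i=c_i^o-\bg_i^o .
\]
We have to show that $a_i$ acts by zero on $H^*(C^I,\cP)$.

\subsection{Exchange and partial Frobenius}

\begin{lemma}\label{lem:eigen}
The class $a_i$ is independent of $o$. It satisfies $\Fr_ia_i=qa_i$, and $\Fr_ja_i=a_i$ for $j\ne i$.
\end{lemma}

\begin{proof}
The costalks of $V_\tau$ at closed points lie in degree $2$. So the $!$-restriction of $\cP$ to $\{x_i=x_j\in\Sigma\}$ lies in degree $4$, and restriction to $Y_{ij}$ is injective on $\Ext^2(\cP,\cP)$. On $Y$, the class $D$ is the Gysin image of $\Omega$. By Remark \ref{rem:weights} and the projection formula, the diagonal block of $\Omega_{ij}[\delta_{ij}]$ is therefore cup product with $D_{ij}=D_{ji}$. Thus moving $i$ past $j$ as in (a) adds $D_{ij}$ to $c_i$, subtracts it from $c_j$, and leaves the other classes unchanged. By \eqref{eq:gaudin}, the $\bg$'s change in the same way. This proves the first assertion.

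It remains to check that the $\bg$'s satisfy (b). Let $o$ begin with $j$ and let $o'$ end with $j$. For $i\ne j$, only one term of $\bg_i$ involves $j$, and
\[
\Fr_j\cdot\frac1{\Fr_j-1}D_{ij}=\frac{\Fr_j}{\Fr_j-1}D_{ij}
\]
is the required identity. For $\bg_j$, use $(\Fr\otimes\Fr)D=qD$. It shows that $\Fr_j$ multiplies the term of index $jj$ by $q$, and that for $i\neq j$
\[
\Fr_j\cdot\frac{\Fr_i}{\Fr_i-1}D_{ji}=q\cdot\frac1{\Fr_i-1}D_{ji}.\qedhere
\]
\end{proof}

\subsection{Reduction to one leg}

\begin{lemma}\label{lem:oneleg}
There are $S_\tau$-equivariant maps
\[
\alpha_V:\fA^b_\tau\otimes H^0(C,V_\tau)\to\fA^b_\tau\otimes H^2(C,V_\tau),
\]
natural in $V\in\Rep(\LG)$ and satisfying $\Fr\circ\,\alpha_V=q\,\alpha_V\circ\Fr$, such that for all $I$ and $V_I$ the class $a_i$ acts on cohomology by $\alpha_{V_i}\otimes1$. This remains true after fixing some of the other legs at a point of $U$.
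\end{lemma}

\begin{proof}
The sheaf $\cP$ is a direct summand of a sum of external products of pure sheaves of weight zero, compatibly with the partial Frobenius maps. On the K\"unneth component of $\Ext^2(\cP,\cP)$ of multidegree $(n_j)$, the operator $\Fr_j$ has weights $\ge n_j$. By Lemma \ref{lem:eigen}, $a_i$ therefore has degree $0$ in each leg $j\ne i$ and degree $2$ in the leg $i$. Its action on cohomology is thus induced by a morphism of sheaves
\[
\alpha:R^0p_*\cP\to R^2p_*\cP,\qquad p:C^I\to C^{I\setminus\{i\}},
\]
which commutes with the partial Frobenius maps. Both sheaves are direct images from $U^{I\setminus\{i\}}$. So $\alpha$ is determined by its stalk at $y=(u,\dots,u)$, for a fixed $u\in U(\overline\FF_q)$. With $V=V_i$ and $W=\bigotimes_{j\ne i}V_j$, this stalk is a $\sW^{I\setminus\{i\}}$-equivariant map
\[
\bigoplus_\tau\bigl(\fA^b_\tau\otimes H^0(C,V_\tau)\otimes W\bigr)^{S_\tau}\to\bigoplus_\tau\bigl(\fA^b_\tau\otimes H^2(C,V_\tau)\otimes W\bigr)^{S_\tau}.
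\]

Choose an ordering that begins with $i$. Over $C\times\{y\}$, fusion of the other legs identifies $K$ with the cohomology of Shtukas with two legs, the second of which sits at $u$ and carries $\Sat(W)$. This complex is functorial in $W\in\Rep(\Gc)$, compatibly with $c_i$ and, by Remark \ref{rem:weights}, with \eqref{eq:split}. The restriction of $\bg_i$ is also functorial in $W$, because its terms with $j\ne i$ add up to the action of $\gc$ on $W$.

Every representation of $\Gc$ is a summand of one of $\LG$. So for fixed $V$ the maps above form a morphism of $\sW$-systems in $W$. By Lemma \ref{lem:isolate} it comes from unique maps $\alpha_V$. Their naturality in $V$ and their relation with Frobenius follow from those of $a_i$.
\end{proof}

\subsection{Fusion and the end of the proof}

\begin{lemma}\label{lem:derivation}
For $x\in\fA_\tau^b$, $w\in H^0(C,V_\tau)$ and $w'\in H^0(C,V'_\tau)$, we have
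\[
\alpha_{V\otimes V'}(x\otimes(w\cup w'))=\alpha_V(x\otimes w)\cup w'+w\cup\alpha_{V'}(x\otimes w').
\]
\end{lemma}

\begin{proof}
Take three legs carrying $V,V',W$, with the third fixed at $u$. Restriction to $x_1=x_2$ followed by (c) gives a map
\[
H^*(C^2\times\{u\},K(V,V',W))\to H^*(C\times\{u\},K(V\otimes V',W))
\]
which intertwines $c_1+c_2$ with the class of the merged leg. On both sides the determinant classes preserve the cohomology of $\cP^b$ and its complement. So the block of this map between the two sheaves $\cP^b$ is again an intertwiner. That block comes from a morphism of sheaves, which is determined by its restriction to $U$. It is therefore the cup product.

The cup product also intertwines $\bg_1+\bg_2$ with the class $\bg$ of the merged leg. This is clear for the terms involving the third leg. Put $R=(1\otimes\varphi_{11}(\Fr))D$. The remaining terms add up to
\[
R_{11}+(R_{12}-\tfrac12D_{12})+(R_{21}+\tfrac12D_{21})+R_{22}=R_{11}+R_{12}+R_{21}+R_{22},
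\]
which on $x_1=x_2$ is the action of $R$ on $V\otimes V'$.

Subtracting, we get the identity on $S_\tau$-invariants after tensoring with any $W$. This suffices, since each irreducible representation of $S_\tau$ occurs in some $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gaudin}]
By Lemma \ref{lem:oneleg} it is enough to show that $\alpha_V=0$. Let $Q_0\subset Q\subset\LG$ be the geometric and arithmetic monodromy groups of $\tau$. Both are reductive, so $H^0(C,V_\tau)=V^{Q_0}\cong H^2(C,V_\tau)(1)$. A matrix coefficient of $\alpha_V$ with respect to $\fA_\tau^b$ is then an endomorphism of $V^{Q_0}$ which is natural in $V$ and commutes with $Q$.

Take for $V$ the right regular representation $\mathcal O(\LG)$. By Lemma \ref{lem:derivation} and naturality, the matrix coefficient is a derivation of $\mathcal O(\LG/Q_0)$ commuting with left translations. It also commutes with right translation by $Q$. So it is the invariant vector field given by an element of $(\gc/\Lie Q_0)^Q$. This space is zero, because $Q$ is reductive and $\gc^Q=0$. Every $V$ embeds in a sum of regular representations, so $\alpha_V=0$.
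\end{proof}

\section{Diagonal cycle and intersection number}\label{sec:diag}
In this section $\s$ is a new elliptic parameter of $H$, and $G=H\times H$.

\subsection{Diagonal cycle and intersection pairing}\label{sec:pairing}
Let $c$ be the Chevalley involution of ${}^L\!H$, so that the fiberwise Verdier dual of $\Sat(V)$ is $\Sat(c^*V^*)$, and $\s^\vee=c\circ\s$. Over $U^I$, duality gives the fiberwise intersection pairing
\[
\beta:K(V_I)\otimes K(c^*V_I^*)\to k.
\]

\begin{lemma}\label{lem:radical}
We have $\fA_\s^b=0$ for $b<0$. Under $\beta$, the $\s$-part pairs only with the $\s^\vee$-part. Its quotient by the radical is $(A_\s\otimes\boxtimes_iV_{i,\s})^{S_\s}$ for a quotient $A_\s$ of $\fA_\s^0$ independent of $V_I$. The space $A_\s^{S_\s}$ consists of the cusp forms with parameter $\s$. If $\s$ is stable or $H$ is generically split, then $\dim A_\s<\infty$.
\end{lemma}

\begin{proof}
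The sheaf $\cH^b(K)$ has weights $\le b$, and $\cP^b$ has weight zero. This gives the first assertion.

Let $N^b$ be the system of Theorem \ref{thm:smooth} with no fixed legs. For a system $N$, put $N^\dagger(V)=N(c^*V^*)^*$. Duality is compatible with fusion and partial Frobenius, so $\beta$ is a morphism of systems $N^b\to(N^{-b})^\dagger$. The operation $\dagger$ exchanges $\s$-isotypic and $\s^\vee$-isotypic systems. By Lemma \ref{lem:isolate}, the $\s$-part therefore pairs only with the $\s^\vee$-part, and only for $b=0$. The radical is the kernel of a morphism of systems, so it corresponds to a subrepresentation of $\fA^0_\s$.

For $V=\one$, the pairing is the nondegenerate one on $C_c(\Bun_H(\FF_q))$. So $A_\s^{S_\s}$ is the $\s$-part of this space. It consists of compactly supported Hecke eigenfunctions, which are cuspidal and span a finite-dimensional space \cite{VLaf}. The group $Z(\Hc)^\Gamma$ acts trivially on $\fA_\s$ \cite[\S6]{LZ}, so $A_\s=A_\s^{S_\s}$ when $\s$ is stable. For split groups, $N^b(V)$ is finitely generated over a spherical Hecke algebra \cite{Xue1}. Its $\s$-part is a summand on which that algebra acts by a character, so it is finite-dimensional.
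\end{proof}

We have $Z_v(V\boxtimes V')=Z_v(V)\boxtimes Z_v(V')$, so the variety $\cX_v$ of $G$ lies in the square of that of $H$. Hence $\bs$ and $\bs^\vee$ are new elliptic parameters of $G$. By the K\"unneth formula and Lemma \ref{lem:radical}, $\cP^0_{\bs}=\cP^0_\s\otimes\cP^0_{\s^\vee}$ over $U^I$.

The sheaves $\Sat(V_{\lambda_i})$ are self-dual. Over $U^I$, the cycle class of the diagonal is the morphism $\beta$, viewed as a linear form on the cohomology of $G$-Shtukas; compare \cite[\S4.2]{Wang}. Its restriction to $\cP^0_{\bs}$ extends uniquely to a map $\cP^0_{\bs}\to k$ on $C^I$. This gives the linear form
\[
[\Delta]_{\bs}:IH_c^*(\Sht_{G,\le\lambda_I})_{\bs}\to H^{2r}(C^I,\cP^0_{\bs})\to H^{2r}(C^I,k)=k.
\]
By Remark \ref{rem:weights}, every Frobenius-invariant extension of the class of the diagonal over the bad fibers restricts to this form. By the same remark, the intersection pairing between the $\bs$-part and the $\bs^\vee$-part vanishes on the summands with $b\ne0$. On those with $b=0$ it is cup product followed by $\beta\otimes\beta$.

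\subsection{Intersection number as a trace}

\begin{lemma}\label{lem:trace}
If $\dim A_\s<\infty$, then $\cI_{\lambda_I}(\s)$ is well defined and equals
\[
\frac1{|S_\s|}\sum_{h\in S_\s}\tr(h,A_\s)\int_{C^I}\tr\Bigl(h\,\bg_1\cdots\bg_r,\ \bigotimes_iV_{\lambda_i}\Bigr).
\]
Here the $\bg_i$ are formed for $H$ and $\s$, and are multiplied in $H^*(C^I,\boxtimes_i\End(V_{\lambda_i})_\s)$.
\end{lemma}

\begin{proof}
Let $\cF=(A_\s\otimes\boxtimes_iV_{\lambda_i,\s})^{S_\s}|_{U^I}$. If $\cF\ne0$, then $Z(\Hc)^\Gamma$ acts trivially on $\bigotimes_iV_{\lambda_i}$. The relative dimension of $\Sht_{H,\le\lambda_I}$ is then even, so $\beta$ is symmetric.

By Lemma \ref{lem:radical}, dividing both factors by their radicals gives a split surjection $\cP^0_{\bs}\to j^I_*\End(\cF)$, and likewise for $\bs^\vee$. The intersection pairing factors through these quotients. There it is $(x,y)\mapsto\int\tr(xy)$, which is perfect by Poincar\'e duality. The two diagonal classes also factor, and become $x\mapsto\int\tr(x)$. So the admissible classes $z$ are exactly the lifts of $\mathrm{id}\in H^0(C^I,j_*^I\End(\cF))$.

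Apply Theorem \ref{thm:gaudin} to $G$ and $\bs$. As $G$ acts on $\cV$ through the first factor, $c_i$ acts on the quotient by left multiplication by $\bg_i$. Hence $\cI_{\lambda_I}(\s)=\int\tr(\bg_1\cdots\bg_r,\cF)$ for every $z$. Writing the projector onto $S_\s$-invariants as an average gives the formula.
\end{proof}

\subsection{Relation with the \texorpdfstring{$L$}{L}-function}

\begin{prop}\label{prop:wick}
Let $t_i:\End(V_i)\to k$ be linear forms invariant under $\s(\sW)$, and put $E_iX=\sum_at_i(XX_a)X^a$. Then
\[
\int_{C^I}(t_1\otimes\cdots\otimes t_r)(\bg_1\cdots\bg_r)=\mathscr L_\s(E_1,\dots,E_r).
\]
\end{prop}

\begin{proof}
The restriction of $t_i$ to $\hc$ is $\s$-invariant, so it vanishes by ellipticity. In particular $t_i(XY)=t_i(YX)$ for $X,Y\in\hc$.

Expand $\bg_1\cdots\bg_r$ as a sum over maps $f:I\to I$, choosing the term of index $(i,f(i))$ in $\bg_i$. Then $V_j$ is acted on by $1+|f^{-1}(j)|$ elements of $\hc$. If $j$ is not in the image of $f$, the form $t_j$ kills the term. So only permutations contribute, and their contributions factor over cycles.

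Under Poincar\'e duality, $D$ is the kernel of the map induced by $\Omega$ on cohomology. Pairing the first factor of the term of index $(i,j)$ with a class $w\in H^*(C,\hc_\s)$ by means of $t_i$ therefore gives $\varphi_{ij}(\Fr)E_iw$. By the K\"unneth formula for the diagonal, a cycle $i_1\to i_2\to\cdots\to i_m\to i_1$ thus contributes
\begin{equation}\label{eq:cycle}
\str\Bigl(E_{i_m}\cdots E_{i_1}\prod_{a\in\mathbb Z/m}\varphi_{i_ai_{a+1}}(\Fr)\Bigr).
\end{equation}

For $J\subset I$, put $\partial_J=\prod_{i\in J}(\log q)^{-1}\partial/\partial s_i$. Then $\partial_I\Lambda/\Lambda$ is the sum, over partitions of $I$, of the products of $\partial_J\log\Lambda$ over the blocks $J$. It remains to show that $\partial_J\log\Lambda(0)$ is the sum of \eqref{eq:cycle} over the cyclic orders on $J$.

Replace $\Fr$ by $x\Fr$ on both sides. Both become rational functions of $x$ that are regular at $0$ and at $1$, so we may compare power series. We have
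\[
\log\Lambda=-\frac{\log q}2\sum_is_i\str(E_i)+\sum_{n\ge1}\frac1n\str\bigl((x\Fr\,q^{-s_rE_r}\cdots q^{-s_1E_1})^n\bigr).
\]
Applying $\partial_J$ at $0$ inserts $-E_i$, for each $i\in J$, into one of the $n$ factors. Cyclic rotation acts freely on these choices and cancels the factor $1/n$. Read the resulting word cyclically from right to left. An orbit is then given by a cyclic order on $J$, together with the number of factors $x\Fr$ between each $E_i$ and its successor $E_j$. This number is any integer $\ge0$ if $j>i$, and any integer $\ge1$ if $j\le i$.

Including the minus sign, the two geometric series sum to $1/(x\Fr-1)$ and $x\Fr/(x\Fr-1)$. For $j\ne i$ these are the values $\varphi_{ij}(x\Fr)$. For $J=\{i\}$, the linear term of $\log\Lambda$ supplies the missing $-1/2$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $h\in S_\s$, the forms $t_i=\tr(h\,\cdot\,,V_{\lambda_i})$ are $\s$-invariant. The formula follows from Lemma \ref{lem:trace} and Proposition \ref{prop:wick}.

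By the symmetry noted in the last proof, on $V_{\lambda_i}$ we have
\[
\tr(hXY)=\tr(hYX)=\tr(XhY)=\tr\bigl(h\,(\Ad(h^{-1})X)\,Y\bigr).
\]
So $E_{\lambda_i}(h)$ vanishes on $(\Ad(h)-1)\hc$. It commutes with $\Ad(h)$, so it preserves the complement $\hc^h$. The summand $(\Ad(h)-1)\hc$ contributes a nonzero constant to $\Lambda$, which cancels in $\mathscr L_\s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
Each $h\in S_\s=Z(\Hc)^\Gamma$ acts trivially on $A_\s$, which has dimension $m(\s)$. It acts on $V_{\lambda_i}$ by a scalar $\omega_i(h)$, and $\prod_i\omega_i(h)=1$ because the stack of Shtukas is nonempty. Since $\hc$ is simple, $E_{\lambda_i}(h)=\omega_i(h)\epsilon_{\lambda_i}$. Hence every term $\mathscr L_\s$ in Theorem \ref{thm:main} equals
\[
\frac{\prod_i\epsilon_{\lambda_i}}{L(0,\hc_\s)}\Bigl(\frac1{\log q}\frac d{ds}\Bigr)^r\Lambda(s,\hc_\s)\Big|_{s=0}.\qedhere
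\]
\end{proof}

\end{document}
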